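# Floer homology and positive contact pairs

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove that a negative and a positive contact structure on a closed three-manifold whose monopole Floer invariants pair nontrivially can be isotoped so that one flow is positively transverse to both. This confirms a conjecture of Massoni, the step from Floer theory to geometry in his approach to the $L$-space conjecture. The same conclusion holds for the two boundary components of any convex symplectic structure on $[-1,1]\times M$. We also show that $S^3$ is the only rational homology sphere on which the hat contact invariants of such a pair can pair nontrivially.

The proof converts an adjunction inequality into an invariant Seifert surface for the link where the two structures are opposite, and then cancels the link along this surface.

## 1. Introduction

We work on a closed, connected, oriented three-manifold $M$. Contact structures are cooriented, and Floer homology has coefficients in $\mathbb F=\mathbb Z/2$.

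**Main Theorem.** *Let $\xi_-$ and $\xi_+$ be a negative and a positive contact structure on $M$ whose invariants in reduced monopole Floer homology satisfy $\langle c(\xi_-),c(\xi_+)\rangle=1$. After an isotopy of each, some vector field is positively transverse to both.*

### 1.1 Overview and motivations

**Contact pairs.** A *contact pair* $(\xi_-,\xi_+)$ consists of a negative and a positive contact structure. It is *positive* if some vector field $\upsilon$ is positively transverse to both. Two pairs are *isotopic* if they are joined by a path of contact pairs. By Gray's theorem, this amounts to moving the two structures independently.

Positive pairs arise by perturbing foliations [ET, Bo, KR], and Colin and Firmo [CF] began the study of the converse. Massoni [Mas] proved that if one member of a positive pair is tight, then $\upsilon$ is transverse to a $C^0$-foliation without spherical leaves. This foliation can be chosen taut if every point lies on a loop positively transverse to both structures.

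**Floer homology.** The contact invariants give classes $c(\xi_\pm)\in HM_*(\mp M)$ in dual reduced groups. Following [Mas], the pair is *algebraically tight* if $\langle c(\xi_-),c(\xi_+)\rangle=1$. Lin [Lin] showed that this holds for the perturbations of a taut foliation on a rational homology sphere.

The $L$-space conjecture predicts that an irreducible rational homology sphere with $HM_*(M)\neq0$ carries a taut foliation. In [Mas, §1.3.1], Massoni proposes three steps in this direction:

1. find an algebraically tight pair;
2. isotope it to a positive pair;
3. show that a tight positive pair yields a Reebless foliation.

The second step is the second conjecture stated there. It asks that a Floer-theoretic count force two separately given structures into a special relative position. For homotopic plane fields, positivity can be achieved when one structure is overtwisted [Mas, §2.1], but that argument does not apply to tight pairs. The survey [Mas26] describes the program as mostly conjectural.

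### 1.2 Statement of results

Our first theorem contains the Main Theorem.

**Theorem A.** *A contact pair $(\xi_-,\xi_+)$ on $M$ is isotopic to a positive pair if either*

- *it is algebraically tight, or*
- *some symplectic form on $[-1,1]\times M$ is a weak filling of $(-M,\xi_-)\sqcup(M,\xi_+)$.*

Both hypotheses imply tightness, so Massoni's theorem then provides a foliation transverse to the same flow as $\xi_\pm$. The second hypothesis is what Eliashberg and Thurston obtain from a taut foliation. Nothing is assumed about the symplectic form in the interior.

The Ozsváth–Szabó invariants $\hat c(\xi_\pm)\in\widehat{HF}(\mp M)$ of [OS] can also be paired. Their pairing recognizes the sphere.

**Theorem B.** *If a contact pair on a rational homology sphere $M$ satisfies $\langle\hat c(\xi_-),\hat c(\xi_+)\rangle=1$, then $M\cong S^3$.*

In an $L$-space, each spin$^c$ summand of $\widehat{HF}$ has rank one. Fillable structures on rational homology spheres have nonzero invariant [OO, Gh]. Hence:

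**Corollary C.** *On an $L$-space other than $S^3$, no spin$^c$ structure is induced by both a positive and a negative contact structure with nonzero Ozsváth–Szabó invariants. In particular, an integer homology sphere which is an $L$-space and is symplectically fillable with both orientations is $S^3$.*

For the Poincaré sphere, the last assertion is a theorem of Lisca [Lis].

### 1.3 Discussion

A pair fails to be positive along the set $\Delta_-$ where its members are opposite. Section 3 shows that every loop positively transverse to both structures links $\Delta_-$ nonnegatively. After preparations in Sections 4 and 5, Section 6 dualizes this inequality. It produces a Seifert surface for $\Delta_-$ that is invariant under the flow directing $\xi_-\cap\xi_+$. Section 7 smooths the surface and cancels $\Delta_-$ along it.

Several ideas come from earlier work. The flow and its singularities were studied in [CF, Mas]. Our use of adjunction follows Akbulut–Matveyev [AM]; compare [MR]. The duality is in the spirit of Sullivan [S] and of the dead-end argument in [Mas, Appendix B]. The plugs in Section 5 are modeled on those of Wilson [W] and Honda–Huang [HH], and Lemma 4.4 is a relative of Giroux's elimination lemma [Gi1]. The surface is an analogue of the holomorphic curves that Taubes [T2] found bounding the zero set of a near-symplectic form, although we do not use his theorem.

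We do not address steps 1 and 3 above. In particular, we do not claim that the foliation obtained from Theorem A is Reebless.

## 2. The flow of a contact pair

### 2.1 Rising paths and good planes

Choose contact forms with $\pm\alpha_\pm\wedge d\alpha_\pm>0$. Orient both plane fields by their coorientations and the orientation of $M$. Our $\alpha_-$ is the negative of the one in [Mas].

Let $\Delta_+$ (resp. $\Delta_-$) be the set where $\alpha_-$ is a positive (resp. negative) multiple of $\alpha_+$. The pair is positive exactly when $\Delta_-=\varnothing$. The vector field $X$ defined by
$$\iota_X\mathrm{dvol}=\alpha_+\wedge\alpha_-$$
is tangent to both structures and vanishes exactly on $\Delta=\Delta_+\sqcup\Delta_-$. We say that an orbit *starts* at its backward limit and *ends* at its forward limit.

A vector or a path is **rising** if both $\alpha_\pm$ are positive on it. Rising vectors form a nonempty open convex cone at each point of $M\setminus\Delta_-$, so concatenations of rising paths can be smoothed.

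Away from $\Delta$, the plane $\ker(a\alpha_++b\alpha_-)$ is **good** if $ab>0$ and **mixed** if $ab<0$. An embedded surface $A$ is *good* if $\alpha_+|_A=-c\,\alpha_-|_A$ for a smooth function $c>0$, and *mixed* if the same holds with $c<0$. Such surfaces are tangent to $X$.

The contact conditions give
$$\mathcal L_X\alpha_\pm=a_\pm\alpha_\pm-k_\pm\alpha_\mp,\qquad k_\pm>0,\tag{2.1}$$
with smooth coefficients [Mas, §2.1]. Thus the forward flow preserves good planes, while the backward flow preserves mixed planes and rising vectors. On a flow box, a contact pair tangent to the flow is the same as two cooriented line fields on the transversal, rotating so that the good sector strictly widens.

If $x\notin\Delta$, the mixed sectors along its forward orbit, pulled back to $x$, shrink to a single mixed plane. This follows from (2.1) by the Perron–Frobenius contraction; it is the plane $\eta_s$ of [Mas, §2.2]. Its trace on a transversal is the **stable line**.

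A **future set** in $M\setminus\Delta_-$, or in a cover of it, is an open set that no rising path can leave.

**Lemma 2.1.** *A future set $F$ is invariant under $X$. Its frontier is locally a Lipschitz graph. A rising path meets the frontier at most once, passing into $F$.*

*Proof.* Let $x\in F$ and let $x'$ be a nearby point on its orbit. In a flow box, choose a constant vector $u$ that is rising along the segment between them. For small $\epsilon>0$, the point $x-\epsilon u$ lies in $F$, and the straight path from it to $x'$ is rising. So $x'\in F$. The other claims hold because the rising cones locally contain a constant open cone. ∎

The same statement holds with the direction of paths reversed.

### 2.2 Charts

A **negative chart** is a region with a submersion $z$ on which, after rescaling the forms,
$$\alpha_\pm=\sigma\pm dz .$$
The contact conditions read $dz\wedge d\sigma>|\sigma\wedge d\sigma|$. So $\sigma$ is a Liouville form on each level of $z$, and $X$ is a negative multiple of its Liouville field. The zeros of $X$ in the chart belong to $\Delta_-$, and the nondegenerate ones are sinks or saddles in their levels. Away from $\Delta$, any submersion with mixed levels defines a negative chart, after a choice of sign.

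Replacing $\alpha_-$ by $-\alpha_-$ reverses $X$, exchanges $\Delta_\pm$, and exchanges good and mixed planes. We call this **duality**. The dual of a negative chart is a **positive chart**, where $\alpha_\pm=dz\pm\mu$ and the nondegenerate zeros are sources or saddles.

A pair is **regular** if $\Delta$ is covered by charts and the zeros are those of generic one-parameter families of planar vector fields. They are then nondegenerate except at finitely many saddle-nodes, called *quadratic points*, and $\Delta$ is a link. We orient $\Delta_+$ so that its arcs of sources are rising. Its arcs of saddles are then rising in the opposite direction.

## 3. The linking inequality

### 3.1 A cohomology class

Let $H$ be a homotopy of cooriented plane fields from $\xi_-$ to $\xi_+$. Over $M\setminus\Delta_-$, linear interpolation of the forms closes $H$ into a loop of plane fields. A closed curve $\gamma\subset M\setminus\Delta_-$ thus gives a plane bundle over $\gamma\times S^1$. Its Euler number is even, since $TM$ is trivial. Half of it defines a class
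$$h\in H^1(M\setminus\Delta_-;\mathbb Z),$$
up to a universal sign which we now fix.

If $T$ is a rising knot, a trivialization of $H$ over $T\times[0,1]$ gives framings $f_\pm$ of $T$ tangent to $\xi_\pm$. The linear homotopy is transverse to $T$, so the Euler number is $\pm(f_+-f_-)$. We choose the sign so that
$$f_+-f_-=-2h(T).\tag{3.1}$$
For null-homologous $T$, the left side is $\mathrm{sl}_+(T)+\mathrm{sl}_-(T)$, where $\mathrm{sl}_-$ is the self-linking number in $(-M,\xi_-)$.

A small circle around a sink, in its level, is a rising unknot with $\mathrm{sl}_\pm=-1$. So $h=1$ on it. Since the value of $h$ on a meridian of $\Delta_-$ is a local degree,
$$h(\partial D)=\text{the sum of the indices of $X$ in $D$}\tag{3.2}$$
for a disk $D$ in a level of a negative chart, oriented by $d\sigma$.

All this still makes sense if $H$ is only defined outside a small ball in $M\times(0,1)$. Let $k\in\pi_3(S^2)=\mathbb Z$ be the obstruction to extending it.

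**Lemma 3.1.** *For a regular pair, $h(\Delta_+)=\pm k$ with a universal sign. In particular, $h(\Delta_+)=0$ for a genuine homotopy.*

*Proof.* Perturb $H$ away from $M\times\{0\}$ to make it generic. Let $\Sigma_\pm\subset M\times[0,1]$ be the set where it equals $\pm\xi_+$. These are disjoint oriented surfaces meeting $M\times\{0\}$ in $\Delta_\pm$, and $\Sigma_-$ misses $M\times\{1\}$. They meet the boundary of the ball in links with linking number $\pm k$. Extend them over the ball, so that $\Sigma_+\cdot\Sigma_-=\pm k$.

Up to sign, $h(\gamma)=(\gamma\times[0,1])\cdot\Sigma_-$. Push $\Sigma_-$ down to $M\times\{0\}$, and intersect the resulting three-chain with $\Sigma_+$. We obtain a one-chain whose boundary consists of $\Sigma_+\cap\Sigma_-$ and the points counted by $h(\Delta_+)$. ∎

### 3.2 Consequences of Floer theory

**Proposition 3.2.** *Under either hypothesis of Theorem A, there is a homotopy $H$ such that $h(T)\geq0$ for every rising loop $T$.*

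*Proof.* First assume algebraic tightness. Besides duality and the composition law, we use three facts about monopole Floer homology.

- A Weinstein cobordism from $\xi$ to $\xi'$, reversed and given its canonical spin$^c$ structure, sends the contact invariant of $\xi'$ to that of $\xi$ [Ech].
- The contact invariant lies in the grading given by the plane field. A cobordism map in a spin$^c$ structure $\mathfrak s$ vanishes between two gradings unless $\mathfrak s$ comes from an almost complex structure with those complex tangencies on the boundary [KMOS; KM, §3.3].
- If this map is nonzero, then $|\langle c_1(\mathfrak s),\Sigma\rangle|\leq2g-2$ for every embedded surface $\Sigma$ of genus $g\geq1$ and square zero. This is the adjunction inequality, obtained by stretching along $S^1\times\Sigma$ [KM, §40].

*Step 1: testing finitely many knots.* Given knots $K_1,\dots,K_n$, choose Legendrian representatives $L_i^\pm$ for $\xi_\pm$ that form a link for each sign. Form the connected sum of $L_i^+$ with a Legendrian $(2,2g_i+1)$ torus knot with $\mathrm{tb}=2g_i-1$ and $\mathrm{rot}=0$. This adds $2g_i$ to $\mathrm{tb}$ and preserves $\mathrm{rot}$.

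Attach Weinstein handles to the two ends of $[-1,1]\times M$ along the resulting links, and call the result $E$. The two cores for $K_i$, joined by the obvious cobordism, form a closed surface $\Sigma_i$ of genus $g_i$. Taking $g_i$ large and negatively stabilizing $L_i^+$, we arrange that $\Sigma_i^2=0$.

Let $\xi_\pm'$ be the surgered structures. By naturality,
$$1=\sum_{\mathfrak s}\big\langle HM(E,\mathfrak s)\,c(\xi_-'),\,c(\xi_+')\big\rangle,$$
where $\mathfrak s$ is canonical on the two Weinstein cobordisms. Choose a nonzero term. By the grading statement, the obstruction to an almost complex structure vanishes on $E$. It also vanishes on the Weinstein cobordisms, so their almost complex structures extend over $[-1,1]\times M$, inducing $\mathfrak s$. The complex tangencies give a homotopy $H$, and adjunction gives
$$|\langle c_1(\mathfrak s),\Sigma_i\rangle|\leq2g_i-2\quad\text{for all }i.\tag{3.3}$$

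*Step 2: rising knots.* Suppose that $K_i=T$ is rising. Take for $L_i^\pm$ Legendrian approximations whose positive transverse push-offs are $T$ in $(M,\alpha_+)$ and $-T$ in $(-M,-\alpha_-)$. Measure their classical invariants, before the connected sum, against $f_\pm$ and the trivialization of $H$. Then $\mathrm{tb}_\pm=\mathrm{rot}_\pm$, and
$$0=\Sigma_i^2=\mathrm{tb}_++\mathrm{tb}_-+2g_i-2+f_+-f_-,\qquad |\langle c_1(\mathfrak s),\Sigma_i\rangle|=|\mathrm{rot}_++\mathrm{rot}_-|.$$
So (3.3) gives $f_+-f_-\leq0$, that is, $h(T)\geq0$.

*Step 3: one homotopy for all loops.* Fix knots generating $H_1(M)$, with their Legendrian representatives, and always include them in the list. Two homotopies differ over the two-skeleton by a class $u\in H^1(M)$. This changes $h$ by $\pm u$ and $\langle c_1(\mathfrak s),\Sigma_i\rangle$ by $\pm2u(K_i)$. By (3.3), only finitely many classes $h$ can arise in Step 1.

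If each of them were negative on some rising loop, we could perturb these loops to knots and add them to the list. This would contradict Step 2.

Now assume the symplectic hypothesis. Let $H$ come from a tame almost complex structure preserving $\xi_\pm$. The manifold $E$ is again a weak filling, so it embeds in a closed symplectic manifold with $b^+>1$ [El, Et]. The canonical class has nonzero Seiberg–Witten invariant [T1]. Hence (3.3) holds, and Step 2 applies. ∎

**Proposition 3.3.** *Under the hypothesis of Theorem B, the class $h$ is defined and $h(T)\geq1$ for every rising loop $T$. If the pair is regular, then $h(\Delta_+)=1$.*

*Proof.* The pairing respects spin$^c$ structures, so $H$ exists outside a ball. It also respects gradings, and the grading of $\hat c(\xi)$ is $-d_3(\xi)-\frac12$. Therefore the obstruction $k$ is the same as for the standard pair
$$\alpha_\pm=r_1^2d\theta_1\pm r_2^2d\theta_2$$
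on $S^3$, whose invariants also pair to $1$. In that example, $\Delta_+$ is a rising meridian of the circle of sinks $\Delta_-$. Lemma 3.1 gives $h(\Delta_+)=1$.

For a null-homologous knot $K$, let $I_m\subset\widehat{HF}(M)$ be the image of the $m$-th level of the knot filtration. Hedden [He] defines $\tau_{\xi_+}(K)$ as the least $m$ such that $I_m$ pairs nontrivially with $\hat c(\xi_+)$. He proves
$$\mathrm{tb}+|\mathrm{rot}|\leq2\tau_{\xi_+}(K)-1$$
for Legendrian representatives of $K$. By his duality for the filtration, $-\tau_{\xi_-}(K)$ is the least $m$ with $\hat c(\xi_-)\in I_m$. Thus $\tau_{\xi_+}(K)+\tau_{\xi_-}(K)\leq0$.

It follows that $\mathrm{sl}_++\mathrm{sl}_-\leq-2$ for null-homologous rising knots, so $h\geq1$ on them. Every rising loop has a positive multiple that perturbs to such a knot. Since $h$ is integral, the claim follows. ∎

## 4. Local modifications

All deformations in this section are through contact pairs.

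### 4.1 Changing the levels of a chart

Let $U$ be a compact region in a negative chart, fibered by disks over an interval or circle of levels. Assume that $X$ points inward along the boundary of each disk.

**Lemma 4.1.** *Let $\lambda_z$ be a smooth family of Liouville forms on the disks, equal to $\sigma$ near $\partial U$. There is a deformation supported in $U$, keeping it a chart, after which $\sigma$ restricts to a positive multiple of $\lambda_z$ on each disk.*

*Proof.* Let $0<\rho\leq1$ be a function that equals $1$ near $\partial U$ and satisfies $X\rho\leq0$. Then
$$dz\wedge d(\rho\sigma)\geq\rho\,dz\wedge d\sigma,\qquad \rho\sigma\wedge d(\rho\sigma)=\rho^2\sigma\wedge d\sigma .$$
So we may deform $\sigma$ to $\rho\sigma$. Since $X$ points inward, $\rho$ can be an arbitrarily small constant on the support of $\lambda_z-\sigma$. There we interpolate linearly to $\rho\lambda_z$. The term $dz\wedge d\sigma$ in the contact condition remains positive of order $\rho$, while the other term has order $\rho^2$. ∎

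Call a sink **radial** if $X$ is a negative multiple of $x\partial_x+y\partial_y$ near it, in coordinates on the levels depending smoothly on $z$.

**Corollary 4.2.**

1. *A compact arc or circle of sinks can be made radial by a deformation in a thin tube around it. For an arc, the tube is slightly longer, and nothing is claimed about zeros in the additional levels.*
2. *Suppose that $U$ lies over an interval, and that each disk near its ends contains a single zero, which is radial. After a deformation supported in the interior of $U$, this holds for every disk.*

*Proof.* Consider a vector field on a disk that equals $X$ near the boundary and whose orbits all end at a radial sink. In polar coordinates adapted to its orbits, the Liouville forms directing it are $G\,d\varphi$, with $G/r^2$ smooth and positive and $\partial_rG>0$. Such forms exist with the given boundary germ, and they form a convex set. By Lemma 4.1 and a partition of unity in $z$, it suffices to construct the vector fields.

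For (1), interpolate between $X$ and the inward radial field. Both are transverse to the small level circles of a quadratic Lyapunov function. At the ends of an arc, interpolate linearly between the new Liouville forms and $\sigma$.

For (2), the fields near the two ends have no closed orbits, by Stokes' theorem. Up to positive factors, they are images of the inward radial field under orientation-preserving diffeomorphisms of the disk. Join these diffeomorphisms by a path, and adjust the resulting fields in a collar of the boundary. ∎

### 4.2 Regluing the flow

**Lemma 4.3.** *Let $D$ be a transversal to $X$ at a nonperiodic point $x$, with stable line $\ell$. Let $\varphi$ be a germ of diffeomorphism of $(D,x)$. Suppose that $d_x\varphi$ is joined to the identity through invertible maps $A_\tau$ with $A_\tau^{-1}\ell$ mixed.*

*Then there is a deformation in an arbitrarily thin flow box along a segment of the forward orbit of $x$, creating no zeros, with the following effect. For $u\in D$ near $x$, the new orbit through $u$ leaves the box where the old orbit through $\varphi(u)$ did.*

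*Proof.* Using a cutoff that varies slowly on a logarithmic scale, extend $\varphi$ to the end of an isotopy $\varphi_\tau$ of $D$. Its support can be arbitrarily small, and its differentials arbitrarily close to the path $(A_\tau)$.

The images under the $A_\tau$ of the closed good sector at $x$ avoid a neighborhood of $\ell$. They therefore lie in the open good sector at a sufficiently late time $T$. If the support is small, the same holds for $d\varphi_\tau$ at every point of $D$.

Cut the flow box $[0,T]\times D$ and reglue it by $\varphi_\tau$. The good sector at the exit still strictly contains the one at the entrance. We can therefore fill the box with monotonically rotating lines. This is a convex choice, so it can be made smoothly in $\tau$, agreeing with the given pair for $\tau=0$ and near the boundary. ∎

### 4.3 Flipping along a good surface

Let $A$ be a good surface on which $\alpha_+|_A$ has no zeros, with tubular coordinate $t$. There are functions $w$ and $r$ on $A$ such that
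$$\alpha_++c\,\alpha_-=w\,dt\ \text{ along }A,\qquad Xt=-rt+O(t^2).$$
The zeros of $X$ on $A$ are those of $w$, and they lie in $\Delta_-$. We call $A$ **attracting** if $r>0$ at these points.

**Lemma 4.4.** *Suppose that $A$ is attracting, and let $w'$ agree with $w$ outside a compact set $K\subset A$. There is a deformation supported arbitrarily near $K$ such that:*

- *the same $1$-form is added to $\alpha_+$ and $\alpha_-$, and it vanishes on $TA$;*
- *$w$ is replaced by $w'$, and $A$ is still attracting;*
- *the zeros of $X$ off $A$ are unchanged.*

*Proof.* Choose a $1$-form $\gamma$ on $A$ with $\gamma\wedge\alpha_+\wedge dt>0$ along $A$. Choose a cutoff $\psi$ on $A$ equal to $1$ on $K$. For a large constant $R$, set
$$\kappa=\frac{w'-w}{1+c}\,dt+R\psi t\,\gamma,\qquad\alpha_\pm^s=\alpha_\pm+s\kappa,\quad s\in[0,1].$$

Along $A$, the form $\alpha^s_\pm\wedge d\alpha^s_\pm$ is affine in $s$. Its $R$-dependent term is $sR\psi\,\gamma\wedge\alpha_\pm\wedge dt$, which has sign $\pm$. The remaining $s$-dependent terms are supported in $K$. So for large $R$, these forms are contact near $A$ with the correct signs.

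The corresponding functions are
$$w_s=w+s(w'-w),\qquad r_s=r+sR\psi k,$$
for some function $k>0$. For large $R$ we have $r_s>0$ wherever $w_s=0$. For small $s$, or outside $K$, this follows from the attracting hypothesis. Otherwise it follows from the size of $R$.

The vector field of $\alpha^s_\pm$ is nonzero along $A$ where $w_s\neq0$, and its normal component is $-r_st+O(t^2)$. By compactness, it has no zeros over $\operatorname{supp}\psi$ with $t$ small and nonzero, uniformly in $s$.

Finally, take $s=\tau\chi(t)$ with $\tau\in[0,1]$. Here $\chi$ is a cutoff equal to $1$ near $0$, with small support and with $\sup|t\chi'|$ small. The only new term in the contact conditions involves $\chi'\,dt\wedge\kappa=O(|t\chi'|)$, so they still hold. The description of the zeros involves no derivatives of $s$, so it holds as well. ∎

## 5. Tame pairs

For a regular pair, a **configuration** $G$ is a finite set of points of $\Delta$, its *vertices*, together with finitely many nonconstant orbits between them, its *edges*.

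An extremity of an edge is **rigid** if the edge is a separatrix there, meaning that it bounds a hyperbolic sector in the level. All extremities at saddles are rigid, and a quadratic point has three separatrices. Every edge starting in $\Delta_-$ is rigid at its start. Put
$$d(G)=\#\{\text{nondegenerate vertices}\}-\#\{\text{rigid extremities}\}.$$

**Definition.** A regular pair is **tame** if:

- **(T1)** every orbit starts and ends in $\Delta$;
- **(T2)** any point of $M\setminus\Delta_-$ can be joined to any other by a rising path;
- **(T3)** the configurations of the same combinatorial type as $G$ form a manifold of dimension $d(G)$. In particular, $d(G)\geq0$ for every configuration.

**Proposition 5.1.** *Every contact pair is isotopic to a tame pair.*

*Proof.*

*Step 1: an open book.* By Giroux [Gi2], $\xi_-$ is supported by an open book of $-M$ with connected binding $B$. Choose coordinates $(r,\theta,z)$ near $B$, with pages $\theta=\mathrm{const}$. Isotope $\xi_+$ so that $\alpha_+=dz-r^2d\theta$ on a thin tube around $B$.

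Let $W$ be the closed complement of the tube, fibered by $\theta$. Define $V$ on $W$ by $\iota_V\mathrm{dvol}=\alpha_+\wedge d\theta$. It directs the characteristic foliations of the pages, enters along $\partial W$, and has nonzero divergence at its zeros.

*Step 2: removing recurrence from the pages.* We isotope $\xi_+$ in the interior of $W$ so that the zeros of $V$ are generic and are the only chain recurrent points on each page.

Call a subset of $W$ *small* if each component of its intersection with a page lies in a disk where $V$ has nonzero divergence, for some area form. By Stokes' theorem, such a disk contains no closed orbit and no cycle of connections. So if the zeros are generic and the chain recurrent sets lie in a small set, they consist of zeros, by Poincaré–Bendixson. Chain recurrent sets are upper semicontinuous. It is therefore enough to confine them to a small open set and then perturb generically.

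Start with generic zeros, and let $N_0$ be a small compact neighborhood of them. Choose finitely many disjoint rectangles transverse to $V$, each containing a smaller rectangle called its *core*. We require every forward orbit from $W\setminus\operatorname{int}N_0$ to meet the interior of a core. Thicken the rectangles to disjoint boxes with coordinates $(s,y,\theta)$, $|s|\leq s_0$, in which the rectangle is $\{s=0\}$ and $\alpha_+=dy-s\,d\theta$.

We first describe a planar model. Fix $a>1+1/s_0$ and $c\gg b\gg a$. Choose a function $\chi(\rho)\geq0$, compactly supported in $(1/s_0,\infty)$, such that:

- $\chi=(\rho+a)/2$ on $[a-1,b]$, and $\chi<\rho$ for $\rho>a$;
- $\chi$ is nondecreasing on $[b,b+1]$ and constant on $[b+1,c]$;
- $\chi$ returns to zero on $[c,2c]$ with $|\chi'|\leq2b/c$, and vanishes afterwards.

Let $g(\rho,\eta)=\chi(\rho)\sin(2\pi\eta)/2\pi$. The Liouville field of $\rho\,d\eta+dg$ is
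$$(\rho+\chi\cos2\pi\eta)\,\partial_\rho-\frac{\chi'\sin2\pi\eta}{2\pi}\,\partial_\eta .$$
It has a source at $(a,\frac12)$, whose basin contains the ray $\{\eta=\frac12,\ \rho\geq a\}$. Consider the backward orbit from $(2c,\eta)$ with $\frac15\leq\eta\leq\frac45$. Its $\eta$-coordinate first moves by $O(b/c)$. It is then driven toward $\frac12$ for a time of order $\log b$ before $\rho$ reaches $a+1$. So this orbit starts at the source.

In each box, let $\tau(y,\theta)$ be a cutoff equal to $1$ near the core. For small $\delta>0$, set
$$\tilde g=g(1/|s|,\,y/\delta)\ \text{ for }s<0,\qquad\tilde g=g(1/|s|,\,y/\delta+\tfrac12)\ \text{ for }s>0,$$
and replace $\alpha_+$ by $\alpha_++\delta\tau|s|\,d\tilde g$. A direct computation shows that $\alpha_+\wedge d\alpha_+$ changes by $O(\delta)$. The same holds when $\tau$ is scaled down to zero, so this is an isotopy.

Where $\tau=1$, the left half of the box carries the planar model, and the right half carries its time-reversed mirror, shifted by half a period. Every point of the core therefore starts at a source or ends at a sink inside the box, and is not chain recurrent.

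For all values of $\tau$, the lines $y\in\delta\mathbb Z$ on the left and $y\in\delta(\mathbb Z+\frac12)$ on the right remain regular orbits. So a sufficiently fine pseudo-orbit crosses a box with $y$ changing by $O(\delta)$.

Now take a fine periodic pseudo-orbit in the new chain recurrent set that is not contained in a box. Straightening it inside the boxes gives a periodic $O(\delta)$-pseudo-orbit of the old field, avoiding slightly smaller cores. For small $\delta$, it cannot meet $W\setminus\operatorname{int}N_0$. Since $N_0$ is small, it stays close to an old zero, away from the boxes. A periodic pseudo-orbit contained in a box cannot cross $\{s=0\}$.

The chain recurrent sets thus lie near the old zeros or in the open half-boxes. This is a small set, because $\alpha_+/|s|$ restricts to a Liouville form on the pages of each half-box.

*Step 3: choosing $\alpha_-$.* By the Thurston–Winkelnkemper construction, $\xi_-$ is isotopic to the kernel of a form equal to $d\theta+\epsilon\lambda$ on $W$, for small $\epsilon>0$. Here $\lambda$ is any $1$-form that is standard near $\partial W$ and satisfies $d\theta\wedge d\lambda<0$. On the tube, the form is $a(r)\,dz+b(r)\,d\theta$, with $a,b>0$ for $r>0$ and $(a,b)=(1,r^2)$ near $B$.

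We take $\lambda$ to be a multiple of $\alpha_+$ near the zeros of $V$, with sign dictated by $d\theta\wedge d\lambda<0$. Near a given page this is possible if the multiple is small. The conditions are convex, so a partition of unity in $\theta$ gives a global choice.

Then $X=V+O(\epsilon)$ on $W$, and $X=V$ near the zeros of $V$, where $\pm\theta/2$ defines a chart. The tube is a positive chart in which $X$ points radially away from the circle of sources $B$. So the pair is regular.

Let $N$ be the union of the tube and a thin compact neighborhood of the zeros of $V$, on which $X=V$. The only nonconstant orbits contained in $N$ join a node and a saddle near a quadratic point. We call them *short*. No two short orbits share an extremity. Define $N'$ in the same way as $N$, with a strictly thinner neighborhood.

*Step 4: (T1) and (T2).* A half-orbit spending finite time outside $N'$ eventually stays in $N$, so it converges to a zero.

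Suppose that half-orbits spending infinite time outside $N'$ exist for arbitrarily small $\epsilon$. By the pigeonhole principle, they contain pairs of close points outside $N'$, separated by a time at least one. The time spent outside $N'$ between these points is bounded in terms of the desired closeness. The function $\theta$ is constant along orbits in $N\cap W$ and varies at rate $O(\epsilon)$ elsewhere. In the limit we obtain a chain recurrent point of $V$ that is not a zero, a contradiction. This proves (T1).

By Conley's theory [Co], every nonconstant orbit of $V$ crosses the boundary of a trapping region in its page, which we may take smooth and transverse to $V$. Hence every regular point lies on a loop in its page along which $\alpha_+>0$. The classes of regular points that are mutually accessible by such paths are open. Since the page minus its zeros is connected, there is only one class.

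Adding a drift of order $\epsilon$ in $\theta$ makes these paths rising. By compactness, for small $\epsilon$, every point outside $N'$ is joined to and from $\partial W$ by rising paths. The set $\mathcal C$ of points on rising loops through $B$ is open, and is invariant by Lemma 2.1. So it contains the tube, and therefore every orbit that leaves $N'$.

The complement of $\mathcal C$ thus lies in the nowhere dense union of $\Delta$ and the short orbits. Any point outside $\Delta_-$ lies on a rising arc with both ends in $\mathcal C$, so it belongs to $\mathcal C$. This proves (T2).

Both arguments are stable under small perturbations supported outside $N$.

*Step 5: (T3).* An orbit is a point of a two-dimensional transversal. Having a prescribed extremity imposes two conditions if that extremity is rigid, and one otherwise. This gives the expected dimension $d(G)$.

The vertices and short edges of a configuration are already cut out transversally, since short orbits have disjoint extremities. Every other edge contains a point outside $N$. There we can deflect it arbitrarily, independently of the other edges, by perturbing $X$. Small perturbations of $X$ outside $N$ come from small perturbations of $\alpha_\pm$. The Sard–Smale theorem, applied to the countably many combinatorial types, gives (T3). ∎

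## 6. An invariant Seifert surface

The hypotheses of Theorems A and B are invariant under isotopy. We may therefore assume that the pair is tame. By Section 3, there is a class $h$ satisfying (3.2) and
$$h(T)\geq\iota\ \text{ for every rising loop }T,\qquad h(\Delta_+)=\iota,\tag{6.1}$$
where $\iota=0$ for Theorem A and $\iota=1$ for Theorem B.

Choose a source $p$ that is a regular value of all the maps sending a configuration to one of its vertices. Then every configuration having $p$ as a vertex satisfies $d\geq1$. Those with $d=1$ are isolated when $p$ is held fixed.

### 6.1 Construction

Consider the $\mathbb Z$-cover of $M\setminus\Delta_-$ associated with $h$. Let $p_k$, $k\in\mathbb Z$, be the lifts of $p$, and define
$$f(x)=\max\{k:\text{there is a rising path from }p_k\text{ to }x\}.$$
By (T2) and (6.1), this function is finite and locally bounded. It increases by one under the generating deck transformation.

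Each $\{f\geq k\}$ is a future set. We call its frontier a **sheet**. By Lemma 2.1, the sheets form a locally finite family of invariant Lipschitz surfaces. Let $S\subset M\setminus\Delta_-$ be the projection of their union. Let $m(x)$ be the number of sheets through a lift of $x$.

The set $S$ is closed in $M\setminus\Delta_-$ and invariant. The function $f$ is locally constant off the sheets and jumps by $m(x)$ along a rising path through $x$. If $\iota=1$, then $f(p_0)\leq-1$ while $f\geq0$ just above $p_0$. So in this case $p\in S$.

Let $P=S\cap\Delta_+$.

**Lemma 6.1.**

1. *The set $P$ is finite, and $\sum_{y\in P}m(y)\operatorname{ind}(y)=\iota$. Here the index is $1$ at sources, $-1$ at saddles and $0$ at quadratic points.*
2. *Near a source in $P$, the set $S$ is the level of that source. A sheet through a saddle or quadratic point of $P$ contains every orbit ending there.*
3. *Exactly one orbit of $S$ ends at each sink.*
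4. *Suppose that no orbit of $S$ ends at a given saddle of $\Delta_-$. Near this saddle, $S$ is one half of the unstable manifold of the arc of saddles.*

*Proof.* (1) The arcs of sources and saddles are rising in one direction, so they meet each sheet at most once. Local finiteness gives finiteness of $P$. The number $h(\Delta_+)$ is the total jump of $f$ along $\Delta_+$. There is no net jump at a quadratic point, because $f$ is constant on the nearby short orbits, which join the two branches.

(2) Near a source, every point of $S$ flows backward, within its level, to a source in $P$. This proves the first claim, since sheets are graphs.

Let $y\in P$ be a saddle. The stable manifold of the arc of saddles contains rising curves parallel to the arc, on both sides. They cross any given sheet through $y$. The crossing points flow forward to a saddle in that sheet, which must be $y$.

Now let $y$ be quadratic, so that exactly one orbit ends at $y$. If the sheet is the level of $y$ near $y$, we are done. Otherwise it contains points $x_n\to y$ in other levels. Their backward orbits leave a fixed small neighborhood of $y$, since $P$ is finite. A limit of the exit points lies in the sheet, and its forward orbit stays in the neighborhood. This orbit ends at $y$.

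(3) A small circle around the sink is rising and has $h=1$. It therefore meets $S$ exactly once.

(4) Since $S$ is closed, it avoids a neighborhood of the local stable separatrices, away from the saddle. Near the saddle, it is thus contained in the unstable manifold of the arc. A small circle around the saddle has $h=-1$ and crosses both unstable separatrices against the rising direction. So exactly one of them lies in $S$. The same holds in nearby levels, and closedness makes the choice locally constant. ∎

### 6.2 Rigidity

A point of $\Delta_-$ is **bad** if it is quadratic, or if it is a saddle at which an orbit of $S$ ends. An orbit is **exceptional** if it starts at a bad point or at a saddle in $P$.

Every nonexceptional orbit of $S$ starts at a source or at a saddle covered by Lemma 6.1(4), once we know that $P$ has no quadratic point. Hence $S$ is then a smooth good surface near such an orbit.

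**Lemma 6.2.**

1. *The set $P$ has no quadratic point. Each saddle in $P$ is the end of an orbit of $S$ starting at a source, and these sources can be chosen distinct. They exhaust the sources in $P$ if $\iota=0$, and those in $P\setminus\{p\}$ if $\iota=1$.*
2. *The exceptional orbits end at pairwise distinct sinks.*
3. *There are finitely many bad points.*

*Proof.* (1) For $j\geq1$, let $P_j=\{y\in P:m(y)\geq j\}$. Let $e_j,s_j,q_j$ count its sources, saddles and quadratic points. Let $G_j$ be the configuration whose edges are all orbits ending in $P_j$, and whose vertices are $P_j$ and the starting points of these edges.

Sheets are closed, so by Lemma 6.1(2) each edge starts in $P_j$ or in $\Delta_-$. Each vertex in $\Delta_-$ carries a rigid extremity. Therefore
$$0\leq d(G_j)\leq e_j-s_j-q_j .$$
Moreover, $d(G_1)\geq\iota$ and $\sum_j(e_j-s_j)=\iota$. Writing $G=G_1$, we conclude that
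$$q_1=0,\qquad e_1-s_1=d(G)=\iota .$$
Equality also shows that no edge of $G$ starts at a saddle of $P$.

Given a set $Q$ of saddles in $P$, apply the same count to the edges ending in $Q$, adding the vertex $p$ if $\iota=1$. It shows that these edges start from at least $|Q|$ sources, not counting $p$ when $\iota=1$. Hall's marriage theorem gives the required matching.

(2) We use the following consequence of (T3) and the choice of $p$:

> $(*)$ Every configuration containing $G$ has dimension at least $d(G)$.

Let $\gamma\subset S$ end at $y\in\Delta_-$ with a rigid extremity. Add $\gamma$ and its endpoints to $G$. Each new vertex is compensated by a rigid extremity, so the dimension cannot increase. By $(*)$ it is unchanged. This forces $y$ to be a new vertex and a saddle. It also forces $\gamma$ to start at a source or at another new saddle of $\Delta_-$. In particular, $S$ contains no separatrix ending at a quadratic point.

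Thus any bad point $y$ can be added to $G$ without changing the dimension, together with such a $\gamma$ if $y$ is a saddle. No edge of the enlarged configuration starts at $y$ or at a saddle of $P$.

Now add an exceptional orbit starting at one of these points. Its start is rigid and contributes $-1$. By $(*)$, its end must be a new nondegenerate vertex with a nonrigid extremity. That vertex is a sink. If two exceptional orbits ended at the same sink, adding both would lower the dimension.

(3) Suppose that distinct bad saddles $y_n$ converge to $y$. The separatrices $\gamma_n\subset S$ ending at them accumulate on a separatrix $\gamma\subset S$ ending at $y$. By the above, $y$ is a saddle. The orbit $\gamma$ is not exceptional, since it does not end at a sink.

Near $\gamma$, the set $S$ is therefore swept out by orbits from the same source, or from nearby saddles. So the configurations $G\cup\gamma_n$ converge to $G\cup\gamma$. They have dimension $\iota$, which contradicts isolation. ∎

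## 7. Cancellation

### 7.1 Smoothing the surface

**Proposition 7.1.** *After an isotopy, $\Delta_-$ is the boundary of a smooth compact good surface $S$. It extends across its boundary to an attracting good surface $\hat S$, on which $w$ vanishes transversally along $\partial S$. Moreover, $S\cap\Delta_+=P$, the surface $S$ is a level of a positive chart near each point of $P$, and the orbits of Lemma 6.2(1) persist.*

*Proof.* We modify the flow in thin regions to which orbits do not return. Each time, we keep $S$ upstream of the region and continue it by the new flow. Good planes remain good under the forward flow, so they are transverse to the levels of negative charts. The trace of $S$ on the boundary of a thin tube around an arc of sinks therefore remains a graph over the arc. Thus Lemma 6.1(3) persists.

*Step 1: the saddles in $P$.* Let $q\in P$ be a saddle, and let $\gamma$ be one of the two orbits ending there. The surface $S$ is smooth along $\gamma$. On a transversal in the chart of $q$, the traces of $S$ and of the level of $q$ are both good, hence transverse to the stable line. Choose a germ taking the first curve to the second, with differential a shear along the stable line. Apply Lemma 4.3.

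After doing this for both orbits, the new $S$ is the level of $q$ near $q$. It is then smooth along the two orbits leaving $q$. These orbits end at sinks, so for thin boxes the change affects no other part of $S$.

*Step 2: charts around the bad points.* Let $y$ be bad, and let $\zeta$ be an orbit from $y$ to a sink. Take a transversal to $\zeta$ in the chart of $y$. It carries the function $z'$ from that chart, and the function $z$ pulled back from the chart of the sink.

The kernel of $dz$ is the stable line. Both $dz$ and $dz'$ are positive combinations of $\alpha_+$ and $-\alpha_-$. Choose a function $n$ with $\ker dn$ good, and define a germ $\varphi$ by
$$z\circ\varphi=z'+\mathrm{const},\qquad n\circ\varphi=n .$$
The straight path from the identity to $d\varphi$ satisfies the hypothesis of Lemma 4.3. After regluing, the two functions combine into a submersion with mixed levels near $\zeta$. Do this for the one or two orbits leaving $y$.

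We now have a negative chart, with $z(y)=0$, around the arc formed by $y$, these orbits and their ends. This arc is an attractor in its level. So it has a neighborhood
$$U_y=D\times[-\delta,\delta]$$
with $X$ pointing inward along $\partial D\times[-\delta,\delta]$. By Lemma 6.2, we may choose the $U_y$ pairwise disjoint, each meeting no other bad point or exceptional orbit.

For $z\neq0$, a disk of $U_y$ contains either one sink, or two sinks and a saddle. Each sink receives one orbit of $S$. The saddle emits one and receives none. Hence exactly one orbit of $S$ enters the disk.

The intersection of $S$ with $\partial D\times[-\delta,\delta]$ is smooth and transverse to the levels, including the level $z=0$. It is therefore a single arc, which we call the *entering arc*.

*Step 3: the sinks.* By Corollary 4.2(1), we make all sinks radial outside the regions $\{|z|<\delta/4\}\subset U_y$. We place the additional levels of the tubes inside those regions.

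Outside these regions, the closure of $S$ is now a smooth surface with boundary $\Delta_-$. It extends by the opposite rays at sinks and by the other half of the unstable manifold at saddles. The extension is attracting, and $w$ vanishes transversally along the boundary.

*Step 4: removing the bad points.* Consider one of the two regions $\{\delta/4\leq\pm z\leq\delta\}$ of $U_y$. If its levels contain saddles, the orbits of $S$ leaving them sweep out a band. This band is bounded by the arc of saddles and an arc of sinks, and is disjoint from the orbits through the entering arc.

Apply Lemma 4.4 to the extended band, with $t$ chosen so that $w>0$ inside the band. Take $w'\leq w$, with $0$ as a regular value. Let it agree with $w$ outside $\delta/3\leq\pm z\leq2\delta/3$ and be negative near the level $\pm\delta/2$. Replace the band by $\{w'\geq0\}$. The deformation preserves $\alpha_+-\alpha_-=2dz$, so we still have a negative chart.

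Each disk near $z=\pm\delta/2$ now contains a single zero, which is a radial sink. Apply Corollary 4.2(2) to $\{|z|\leq\delta/2\}$. In this region, redefine $S$ as the closure of the forward orbits through the entering arc. This is a smooth good surface ending on an arc of radial sinks, and it matches $S$ on both sides. ∎

### 7.2 Eliminating the interior zeros

**Lemma 7.2.** *In Proposition 7.1, we can further arrange that $S\cap\Delta_+$ is empty if $\iota=0$, and equals $\{p\}$ if $\iota=1$.*

*Proof.* Let $\gamma$ be an orbit from Lemma 6.2(1), running from a source to a saddle $q$. By the dual of Corollary 4.2(1), make the nearby sources radial. This does not move $S$, which is a level there.

The stable manifolds of the saddles near $q$ sweep out a ribbon along $\gamma$. It is mixed near $q$, and hence all along $\gamma$. It extends past the saddles, and radially past the sources, to a smooth mixed surface $A$. This surface meets $S$ transversally in an arc containing $\overline\gamma$. The flow is normally repelling along its zeros on $A$. So $A$ is an attracting good surface for the dual pair.

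Rescale $\alpha_-$ so that $\alpha_++\alpha_-$ vanishes on $TS$. Apply the dual of Lemma 4.4 to $A$, choosing $w'$ without zeros on $A\cap S$. This is possible because $w$ has the same sign beyond both ends of $\gamma$.

The deformation adds the same form to $\alpha_+$ and $-\alpha_-$. It preserves their sum $\alpha_++\alpha_-$, so $S$ remains good. It removes the two ends of $\gamma$ from $\Delta_+$ and does not change $\Delta_-$. The matched orbits have disjoint closures, so we can treat them one at a time. ∎

### 7.3 Proof of Theorem A

Here $\iota=0$. By Lemma 7.2, $X$ has no zeros in the interior of $S$. So $\alpha_+|_{\hat S}$ has no zeros, once the extension $\hat S$ is taken thin enough.

Rising vectors coorient $S$. For this coorientation, $w$ is positive in the interior of $S$ and negative on $\hat S\setminus S$. Choose a function $w'$ that is negative everywhere and equals $w$ outside a compact neighborhood of $S$. Lemma 4.4 gives an isotopic pair with $\Delta_-=\varnothing$. This pair is positive. ∎

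### 7.4 Proof of Theorem B

Now $\iota=1$, and $p$ is the only zero in the interior of $S$. Let $D\subset S$ be a small disk around $p$, with $X$ outward transverse to $\partial D$. Apply Lemma 4.4 to $\hat S\setminus\{p\}$. Take $w'$ equal to $w$ near $p$, positive in the interior of $D$, negative outside $D$, and vanishing transversally along $\partial D$.

We obtain an isotopic pair with $\Delta_-=\partial D$. The disk $D$ is good, and the linearization of $X$ along $\partial D$ has two negative eigenvalues.

Choose a rising vector field $\upsilon$ on $M\setminus\partial D$ as follows. Near $\partial D$, rescale the forms so that $\alpha_++\alpha_-$ vanishes along $\partial D$. The plane field $\ker(\alpha_+-\alpha_-)$ contains $X$ and is transverse to $\partial D$. Give it a metric for which the linearization of $X$ is negative definite. Let $\upsilon$ be the rotation of $X$ by a right angle, in the rising direction. Extend $\upsilon$ to the rest of $M\setminus\partial D$ by convexity.

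The linearization of $\upsilon$ turns every ray normal to $\partial D$. Thus $\upsilon$ extends to the compact manifold $\hat M$ obtained by blowing up $\partial D$ to a torus. It is tangent to $\partial\hat M$ and transverse to $D$, and every orbit in $\partial\hat M$ meets $D$.

Suppose that some half-orbit misses $D$. Its limit set contains a recurrent orbit in the interior of $\hat M$, disjoint from $D$. Rising is an open condition, so we can close this orbit up to a rising knot $T$ disjoint from $D$. Since $M$ is a rational homology sphere, $h$ is a multiple of the linking number with $\partial D$. Hence $h(T)=0$, contradicting Proposition 3.3 for the new pair.

Therefore $D$ is a global cross-section of the flow, and $\hat M$ is a solid torus with meridian disk $D$. The boundary of this disk meets the meridian of the removed knot once. It follows that $M\cong S^3$. ∎
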